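\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\step}[2]{\medskip\noindent\textbf{$\bullet$ Step #1: #2.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability for the Pr\'ekopa--Leindler inequality]{Stability for the Pr\'ekopa--Leindler inequality with sharp dependence on the weight and sharp leading order in the dimension}
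\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that measurable functions on $\R^n$ with Pr\'ekopa--Leindler deficit $\eps$, for a weight $\lambda\in[\tau,1-\tau]$, lie within $L^1$-distance $C\sqrt{n\eps/\tau}+C_n\eps/\tau$ of one log-concave function, after translation and normalization. Here $C$ is absolute, and the first term is optimal in $\eps$, $\tau$ and $n$. This confirms the dependence on $\tau$ predicted by Figalli, van Hintum and Tiba. The second term is the cost of a linear reduction to log-concave functions, for which it is absent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Pr\'ekopa--Leindler inequality}
Let $\lambda\in(0,1)$, and let $f,g,h:\R^n\to\R_{\ge0}$ be measurable functions with finite positive integrals such that
\begin{equation}\label{cond}
h((1-\lambda)x+\lambda y)\ge f(x)^{1-\lambda}g(y)^\lambda\qquad\forall\,x,y\in\R^n.
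\end{equation}
The inequality of Pr\'ekopa \cite{Pre} and Leindler \cite{Lei} says that $\int h\ge(\int f)^{1-\lambda}(\int g)^\lambda$. For indicator functions this is the Brunn--Minkowski inequality. By a theorem of Dubuc \cite{Dub}, equality forces the three functions to be, almost everywhere, multiples of translates of one log-concave function. With $a=\int g/\int f$, we measure the distance to the equality cases by
\[
\Delta(f,g,h)=\inf_{\tilde h,\,w}\frac{\|h-\tilde h\|_1+\|a^\lambda f-\tilde h(\cdot+\lambda w)\|_1+\|a^{\lambda-1}g-\tilde h(\cdot+(\lambda-1)w)\|_1}{\|h\|_1},
\]
where $\tilde h$ is log-concave and $w\in\R^n$. The choice $\tilde h=0$ shows that $\Delta\le3$.

\subsection{Stability questions}
Suppose that $\lambda\in[\tau,1-\tau]$ with $\tau\in(0,\frac12]$, and that
\begin{equation}\label{almost}
\int_{\R^n}h<(1+\eps)\Big(\int_{\R^n}f\Big)^{1-\lambda}\Big(\int_{\R^n}g\Big)^\lambda .
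\end{equation}
The problem is to bound $\Delta$ in terms of $\eps$, $\tau$ and $n$.

\subsubsection{Stability for sets}
For convex bodies, Figalli, Maggi, Pratelli \cite{FMP} bounded the symmetric difference by $\sqrt{\eps/\tau}$ times a power of $n$. Kolesnikov, Milman \cite{KM} lowered this power, and related the question for symmetric bodies to the logarithmic Brunn--Minkowski conjecture. Barchiesi, Julin \cite{BJ} obtained the bound $C_n\sqrt{\eps/\tau}$ when one of the sets is convex. For arbitrary sets, the first quantitative result in all dimensions is due to Figalli, Jerison \cite{FJ}. Figalli, van Hintum, Tiba \cite{FHT23,FHT24} then proved the bound $C_n\sqrt{\eps/\tau}$ for $\eps$ below a threshold depending on $n$ and $\tau$.

\subsubsection{Stability for functions}
The log-concave case was studied by Ball, B\"or\"oczky \cite{BB} and B\"or\"oczky, De \cite{BD}. The first estimate for arbitrary functions appeared in \cite{BFR}.

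\begin{theorem}[B\"or\"oczky, Figalli, Ramos]\label{thm:BFR}
There are positive constants $\Theta_n$, $Q_n(\tau)$ and $M_n(\tau)$ such that, for $\lambda\in[\tau,1-\tau]$ and $0<\eps<e^{-M_n(\tau)}$, conditions \eqref{cond} and \eqref{almost} imply $\Delta(f,g,h)\le\tau^{-\Theta_n}\eps^{Q_n(\tau)}$.
\end{theorem}

Figalli, Ramos \cite{FR} made the exponent independent of $n$ and $\tau$, and Figalli, van Hintum, Tiba \cite{FHT25} reached the sharp exponent, proving $\Delta\le C_{n,\lambda}\sqrt\eps$. They predicted that the right bound is $C_n\sqrt{\eps/\tau}$, and proved this, with $C_n=n^{O(n)}$, when one of $f,g$ is log-concave. Under the same assumption, Machado, Ramos \cite{MR} obtained $C_n=e^{O(n)}$. Our main result removes the assumption, and also finds the true order of the leading constant.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a dimensional constant $C_n$ with the following property. Let $\tau\in(0,\frac12]$, $\lambda\in[\tau,1-\tau]$ and $\eps>0$. If measurable functions $f,g,h:\R^n\to\R_{\ge0}$ with finite positive integrals satisfy \eqref{cond} and \eqref{almost}, then
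\begin{equation}\label{mainbound}
\Delta(f,g,h)\le C\sqrt{\frac{n\eps}{\tau}}+C_n\frac\eps\tau .
\end{equation}
If $f$ and $g$ are log-concave, the second term can be omitted.
\end{theorem}

Since $\Delta\le3$, it follows that $\Delta\le C_n'\sqrt{\eps/\tau}$ for all $\eps$ and $\tau$, which is the predicted bound. It also follows that $\Delta\le2C\sqrt{n\eps/\tau}$ for $\eps\le c_n\tau$. The second term in \eqref{mainbound} comes from the next theorem, which replaces arbitrary functions by log-concave ones at a linear cost, while keeping the deficit.

\begin{theorem}\label{thm:linear}
In the setting of Theorem~\ref{thm:main}, let $\int f=\int g=1$ and $\eps\le c_n\tau$, where $c_n>0$ is a dimensional constant. Then there are log-concave functions $F,G,H$ satisfying \eqref{cond} such that
\[
\int H\le(1+6\eps)\Big(\int F\Big)^{1-\lambda}\Big(\int G\Big)^\lambda,
\qquad
\|f-F\|_1+\|g-G\|_1+\|h-H\|_1\le C_n\frac\eps\tau .
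\]
\end{theorem}

For $f=g$, a linear bound $C_{n,\lambda}\eps$ on the distance to the log-concave functions was proved in \cite{FHT25}. For sets, \cite{FHT23} contains a linear bound on the distance to the convex hulls, with a worse dependence on $\tau$.

\begin{remark}
Let $A,B\subset\R^n$ be compact sets of volume one with $|(1-\lambda)A+\lambda B|<1+\eps$. Taking a level set of $\tilde h$, we see that $A$ and $B$ differ from translates of one convex set by a volume at most a constant times the right side of \eqref{mainbound}. For convex bodies, symmetric or not, the bound is $C\sqrt{n\eps/\tau}$.
\end{remark}

\begin{example}
The first term in \eqref{mainbound} is optimal, up to an absolute factor, for all $n$, $\tau$ and $\eps\le\tau/n$. The order $\eps/\tau$ in Theorem~\ref{thm:linear} is optimal as well.
\end{example}

\begin{proof}
Let $\lambda=\tau$ and $\eps=n\tau s^2$ with $0<s\le1/n$. Take
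\[
f=\chi_{[0,1]^n},\qquad g=(1+s)^{-n}\chi_{[0,1+s]^n},\qquad h=(1+s)^{-\lambda n}\chi_{[0,1+\lambda s]^n}.
\]
Then \eqref{cond} holds and $\log\int h\le\eps/2$. On the other hand, for every $w$,
\[
\|f-g(\cdot+w)\|_1\ge1-(1+s)^{-n}\ge\tfrac12ns=\tfrac12\sqrt{n\eps/\tau}.
\]
For the second claim let $n=1$ and $s\le\frac14$, and let $f,g,h$ be the indicators of $[0,1]$, $[0,\frac12]\cup[\frac12+s,1+s]$ and $[0,1+\tau s]$. The deficit is $\tau s$. A log-concave function is either at least $\frac12$ on the whole gap, or at most $\frac12$ on one of the two intervals carrying $g$. So its distance from $g$ is at least $s/2$.
\end{proof}

\begin{remark}
One would like to omit the second term of \eqref{mainbound} for all measurable functions. We do not know whether this is possible. Our $C_n$ is large, and we have not tracked it. We also do not treat the Borell--Brascamp--Lieb inequality, for which \cite{FHT25} makes the analogous prediction.
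\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
The proof has four parts, which occupy Sections~\ref{sec:lc}--\ref{sec:general}.
\begin{enumerate}
\item For log-concave functions, we bound the $L^1$-speed of the interpolation between $f$ and $g$ by the second derivative of its logarithmic mass. For this we use the method of the recent proof of the logarithmic Brunn--Minkowski inequality \cite{OAI}.
\item We show that $\Delta$ is small whenever $\eps/\tau$ is small, uniformly in $\tau$. No rate is needed. This is the only place where we use earlier stability results, namely Theorem~\ref{thm:BFR} and Theorem~\ref{thm:LSI} below.
\item As in \cite{BD,BFR}, we pass to the hypographs of $\log f$, $\log g$ and $\log h$. We cut them with convex bodies chosen by a variational problem. This costs a mass $O(\eps/\tau)$, and afterwards \emph{every} cap has small relative deficit. Part (2) then implies that every cap of the three bodies is almost full.
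\item We deduce that Minkowski combination shrinks the remaining holes by a factor $1-2\tau$. Hence the deficit controls their measure, which gives Theorem~\ref{thm:linear}.
\end{enumerate}

Exchanging $f$ and $g$, and increasing $\tau$, we assume from now on that $\lambda=\tau\le\frac12$. We write $|\cdot|$ for Lebesgue measure, $\chi_A$ for the indicator of $A$, and
\[
d(f,g)=\inf_w\|f-g(\cdot+w)\|_1,\qquad A\oplus B=(1-\lambda)A+\lambda B .
\]
The last coordinate of $X\in\R^{n+1}$ is $T(X)$, and $\mu$ is the measure $e^{T(X)}dX$. For compact sets, the Pr\'ekopa--Leindler inequality gives
\begin{equation}\label{muPL}
\mu(A\oplus B)\ge\mu(A)^{1-\lambda}\mu(B)^\lambda .
\end{equation}
The constants $C,c>0$ may change at each occurrence. They are absolute in Section~\ref{sec:lc} and in the final proof of Theorem~\ref{thm:main}. Elsewhere they may depend on the dimension, but never on $\lambda$.

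\section{The case of log-concave functions}\label{sec:lc}

\begin{theorem}\label{thm:lc}
Let $F,G$ be log-concave probability densities on $\R^n$. If $F,G,H$ satisfy \eqref{cond} and $\int H\le1+\eps$, then $d(F,G)\le C\sqrt{n\eps/\lambda}$.
\end{theorem}

The proof rests on a variance inequality.

\begin{lemma}\label{lem:var}
Let $\psi_i(x)=e^{a_i\cdot x+b_i}$, $i=1,\dots,k$, with $a_i\in\R^N\setminus\{0\}$, and let $\ell$ be affine. Suppose that $\pi=e^{-\ell-\sum\psi_i}$ is a probability density and that $\psi_i\in L^2(\pi)$. Write $\E$ for the integral against $\pi$, and $m_i=\E\psi_i$. Then, for all real $c_1,\dots,c_k$,
\[
\min_{\alpha\ \mathrm{affine}}\E\Big(\sum c_i\psi_i-\alpha\Big)^2\le\sum c_i^2m_i-\frac{(\sum|c_i|m_i)^2}{N+\sum m_i}.
\]
\end{lemma}

The method comes from \cite{OAI}, where a related bound is proved for sums of even powers of linear forms. The use of moment coordinates \cite{CK}, the test functions, the tensor estimate and the two applications of Cauchy--Schwarz below are all ideas of that paper; see also \cite{LSX} for centered convex bodies. Since our densities are not even, we give the full argument.

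\begin{proof}
By dominated convergence, we may instead take $\pi=e^{-U}$ with $U=\ell+\frac\kappa2|x|^2+\sum\psi_i$ and $\kappa>0$. Translations preserve this form, so we assume that $\E x=0$.

\step{1}{moment coordinates}
We need a smooth convex $\varphi$ such that $\nabla\varphi$ is a diffeomorphism of $\R^N$ pushing $e^{-\varphi}$ to $\pi$, and $0<D^2\varphi\le\frac4\kappa I$. Condition $\pi$ on a ball of radius $R$ and recenter it, obtaining $\pi_R$. By \cite[Theorem~1.1]{BeB} and \cite[Proposition~3.1 and Remark~3.5]{Kla}, there is a smooth $\varphi_R$ with these Hessian bounds whose gradient pushes $e^{-\varphi_R}$ to $\pi_R$. Place its minimum at $0$. For $x=\nabla\varphi_R(z)$, convexity gives $\varphi_R(y)-\varphi_R(0)\ge(x\cdot y)_+-x\cdot z$. The mean of $x\cdot z$ under $e^{-\varphi_R(z)}dz$ is $N$. Hence
\[
c_\pi|y|-N\le\varphi_R(y)-\varphi_R(0)\le2|y|^2/\kappa
\]
for large $R$, with $c_\pi>0$ independent of $R$. These inequalities also bound $\varphi_R(0)$. So a subsequence converges in $C^1_{\rm loc}$ to a function $\varphi$ whose gradient pushes $e^{-\varphi}$ to $\pi$. Both densities are positive on $\R^N$, and Caffarelli's regularity theory, in the form \cite{CF}, shows by iteration that $\nabla\varphi$ is a smooth diffeomorphism.

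We identify $z$ with $x=\nabla\varphi(z)$ and put $S=D^2\varphi(z)$. In the rest of the proof $\partial_k=\partial/\partial z_k$, while $\nabla$ and $D$ refer to $x$. Repeated coordinate indices are summed, and a colon denotes the scalar product of matrices. The adjoint of $\partial_k$ in $L^2(\pi)$ is $\partial_k^*=x_k-\partial_k$, and $\partial_a\partial_k^*=\partial_k^*\partial_a+S_{ak}$. The operator $\A\zeta=\partial_k^*\zeta_{x_k}$ satisfies $\E[\psi\A\zeta]=\E[\nabla\psi\cdot S\nabla\zeta]$ if one of the two functions has compact support.

\step{2}{test functions}
For $\zeta\in C_c^\infty(\R^N)$, set
\[
M=D^2\zeta,\qquad P=SM,\qquad W_a=\partial_k^*P_{ak},\qquad u=\A(\A-1)\zeta .
\]
Since $P_{ak}=\partial_a\zeta_{x_k}$, the commutation rule gives $W_a=\partial_a(\A-1)\zeta$. Thus, for every smooth $\psi$,
\begin{equation}\label{pair}
\E[u\psi]=\E[W\cdot\nabla\psi]=\E[SMS:D^2\psi].
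\end{equation}
We claim that any $v\in L^2(\pi)$ orthogonal to all these $u$ is affine. The operator $\A$ is the weighted Laplacian of the metric $S^{-1}$ on $x$-space, which is complete because $S$ is bounded. By Chernoff's theorem \cite{Che}, all its powers are essentially self-adjoint on $C_c^\infty$, and hence so is $\A(\A-1)$. So there are $\zeta_j\in C_c^\infty$ with $\zeta_j\to v$ and $\A(\A-1)\zeta_j\to0$ in $L^2(\pi)$. Taking $\psi=\zeta=\zeta_j$ in \eqref{pair} gives $\E\tr\big((SD^2\zeta_j)^2\big)\to0$. Hence $D^2v=0$.

\step{3}{the tensor estimate}
We show that
\begin{equation}\label{tensor}
\E u^2\ge\E[W\cdot D^2U\,W]+\E[D^2U:SMSMS].
\end{equation}
By \eqref{pair}, $u=W\cdot\nabla U-\operatorname{div}W$, so Bochner's identity reads $\E u^2=\E[W\cdot D^2U\,W]+\E\tr\big((DW)^2\big)$. The matrix $R_{ab}=\partial_bW_a$ is symmetric, and $DW=RS^{-1}$. Put $\mathfrak e=\tr(SMSM)$. In the Hilbert--Schmidt norm,
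\[
\tr\big((DW)^2\big)=\|S^{-1/2}RS^{-1/2}\|^2\ge2R:M-\|S^{1/2}MS^{1/2}\|^2=2R:M-\mathfrak e .
\]
As $R_{ab}=S_{bk}P_{ak}+\partial_k^*\partial_bP_{ak}$, we obtain
\begin{equation}\label{t1}
\E\tr\big((DW)^2\big)\ge\E[\mathfrak e+2\,\partial_bP_{ak}\,\partial_kM_{ab}].
\end{equation}
Next, differentiate the equation $\log\det S=U(x)-\varphi(z)$ twice in $z$. Since $\A=U_{x_j}\partial_j-(S^{-1})_{jk}\partial_j\partial_k$, this gives
\[
S\,D^2U\,S=S-\A S-\Gamma,\qquad\Gamma_{ab}=\tr(S^{-1}\partial_aS\,S^{-1}\partial_bS).
\]
Pairing with the compactly supported matrix $MSM$ yields
\begin{equation}\label{t2}
\E[D^2U:SMSMS]=\E\big[\mathfrak e-(S^{-1})_{jk}\,\partial_jS:\partial_k(MSM)-\Gamma:MSM\big].
\end{equation}
We subtract the integrand on the right of \eqref{t2} from that on the right of \eqref{t1}. Both are invariant under dual linear changes of $z$ and $x$. At a given point we may therefore assume that $S=I$ and $M=\operatorname{diag}(\nu_1,\dots,\nu_N)$. With the symmetric tensors $\varphi_{abk}=\partial_a\partial_b\partial_k\varphi$ and $\zeta_{abk}=\zeta_{x_ax_bx_k}$, the difference is
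\[
\sum_{a,b,k}\big[2\zeta_{abk}^2+(2\nu_k+\nu_a+\nu_b)\varphi_{abk}\zeta_{abk}+(\nu_a\nu_b+\nu_a^2)\varphi_{abk}^2\big]
=2\sum_{a,b,k}\Big(\zeta_{abk}+\frac{\nu_a+\nu_b}2\,\varphi_{abk}\Big)^2 .
\]
This is nonnegative, and \eqref{tensor} follows.

\step{4}{conclusion}
Let $s_i=\E[\psi_i\,a_i\cdot Sa_i]>0$. Since $S$ is bounded and $\pi$ has Gaussian decay, we may integrate by parts to get $s_i=\E[x\cdot\nabla\psi_i]$. Using $\E x=0$, we find $\sum s_i\le\E[x\cdot\nabla U]=N$. By \eqref{pair} and Cauchy--Schwarz, for each $i$,
\[
(\E u\psi_i)^2\le m_i\,\E[W\cdot D^2\psi_i\,W],\qquad(\E u\psi_i)^2\le s_i\,\E[D^2\psi_i:SMSMS].
\]
As $D^2U\ge\sum D^2\psi_i$, \eqref{tensor} implies
\[
\sum_i\Big(\frac1{m_i}+\frac1{s_i}\Big)(\E u\psi_i)^2\le\E u^2 .
\]
By Step 2, this holds for every $u\in L^2(\pi)$ orthogonal to the affine functions. Take $u=\sum c_i\psi_i-\alpha$ with the best $\alpha$. Then $\E u^2=\sum c_i\E u\psi_i$, and two more uses of Cauchy--Schwarz give
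\[
\E u^2\le\sum c_i^2\frac{m_is_i}{m_i+s_i}=\sum c_i^2m_i-\sum\frac{c_i^2m_i^2}{m_i+s_i}\le\sum c_i^2m_i-\frac{(\sum|c_i|m_i)^2}{N+\sum m_i}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lc}]
By approximation, we may assume that $F$ and $G$ are upper semicontinuous with compact support. Since $d(F,G)\le2$, we may also assume that $n\eps/\lambda$ is small. For $t\in[0,1]$, set
\[
b_t(p)=(1-t)\max_x\big(p\cdot x+\log F(x)\big)+t\max_y\big(p\cdot y+\log G(y)\big),\qquad H_t(z)=\inf_{p\in\R^n}e^{b_t(p)-p\cdot z}.
\]
By Legendre duality, $H_0=F$, $H_1=G$, and $H_t(z)$ is the maximum of $F(x)^{1-t}G(y)^t$ over $z=(1-t)x+ty$. In particular $H_\lambda\le H$. The function $(t,z)\mapsto H_t(z)$ is log-concave, so $\log\int H_t$ is concave in $t$. As in \cite{BD}, it follows that
\begin{equation}\label{mass}
0\le\log\int H_t\le\eps/\lambda\qquad\forall\,t\in[0,1].
\end{equation}

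Fix $q\ge1$ and finitely many $p_i\in\R^n$, among them the coordinate vectors and their negatives. On $\R^{n+1}$, consider
\[
\psi_{i,t}(x,T)=e^{q(p_i\cdot x+T-b_t(p_i))},\qquad\pi_t=\exp\Big(T-\sum_i\psi_{i,t}-\Phi(t)\Big),
\]
where $\Phi(t)$ makes $\pi_t$ a probability density. Its marginal on $\R^n$ is proportional to
\begin{equation}\label{marg}
\Big(\sum_ie^{q(p_i\cdot x-b_t(p_i))}\Big)^{-1/q},
\end{equation}
and $e^{\Phi(t)}$ is $\Gamma(1+1/q)$ times the integral of \eqref{marg}. Under $\pi_t$, the sum $\sum_i\psi_{i,t}$ has a Gamma distribution with mean $\sum m_i=1/q\le1$. We have $\partial_t\psi_{i,t}=c_i\psi_{i,t}$ for some constants $c_i$, and hence
\[
-\Phi''(t)=\sum c_i^2m_i-\E u^2,\qquad\text{where } u=\sum c_i(\psi_{i,t}-m_i)=-\partial_t\log\pi_t .
\]

Let $\hat\pi_t$ be the translate of $\pi_t$ with barycenter $0$. Replacing every $\psi_{i,t}$ by $\psi_{i,t}(\cdot+tv)$ gives a family of the same form, with the same $\Phi''$ and $\hat\pi_t$. So at any given time we may assume that the barycenter of $\pi_t$ has zero velocity. Then $u$ is orthogonal to the affine functions, and Lemma~\ref{lem:var} gives
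\[
\|\partial_t\hat\pi_t\|_1=\E|u|\le2\sum|c_i|m_i\le2\sqrt{-(n+2)\Phi''(t)} .
\]
For $0<t\le\frac14$, integration and the concavity of $\Phi$ yield
\[
\|\hat\pi_t-\hat\pi_{2t}\|_1^2\le4(n+2)\,t\big(\Phi'(t)-\Phi'(2t)\big)\le4(n+2)\big(\Phi(t)-\Phi(0)+\Phi(2t)-\Phi(3t)\big).
\]
We take marginals, let $q\to\infty$, and then let the $p_i$ exhaust a dense set. The functions \eqref{marg} converge to $H_t$ in $L^1$. With \eqref{mass}, we get
\begin{equation}\label{double}
d(H_t,H_{2t})\le\theta:=C\sqrt{n\eps/\lambda}\qquad\text{for }0<t\le\tfrac14 ,
\end{equation}
where we may assume that $\theta\le\frac16$.

It remains to reach $t=0$ without summing \eqref{double} over all scales. Let
\[
\phi(t)=\sup_w\int\min\{F,H_t(\cdot+w)\}\le1 .
\]
The integrand is jointly log-concave in $t$, $w$ and the space variable, so $\phi$ is log-concave, and $\phi(0)=1$. Therefore $\phi(t)^2\ge\phi(2t)\ge\phi(t)-\theta$ for $t\le\frac14$. If $\phi(t)\ge\frac12$, this gives $\phi(t)\ge1-2\theta$, and then $\phi(2t)\ge1-3\theta\ge\frac12$. Also, $\phi(t)\to1$ as $t\to0$, by Fatou's lemma and the bound $H_t((1-t)x+ty)\ge F(x)^{1-t}G(y)^t$ with $y$ fixed. Doubling from a small dyadic $t$, we reach $\phi(\frac12)\ge1-3\theta$. By \eqref{mass}, $d(F,H_{1/2})\le C\theta$. The same holds for $G$.
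\end{proof}

\section{Qualitative stability, uniformly in the weight}\label{sec:qual}

\begin{prop}\label{prop:qual}
For all $N\ge1$ and $\sigma>0$ there is $\beta>0$ such that the following holds for every $\lambda\in(0,\frac12]$. Let $f,g$ be upper semicontinuous, compactly supported probability densities on $\R^N$. If $f,g,h$ satisfy \eqref{cond} and $\int h\le1+\beta\lambda$, then $d(f,\ell)+d(g,\ell)<\sigma$ for some log-concave $\ell$.
\end{prop}

For small $\lambda$ we deduce this from the following inequality, which is \cite[Theorem~1.12]{FHT25}. Here $\varphi^*$ is the Legendre transform.

\begin{theorem}[Figalli, van Hintum, Tiba]\label{thm:LSI}
Let $e^{-\varphi}$ be a log-concave probability density on $\R^N$. Let $\psi:\R^N\to\R$ be such that $u=e^{-\psi}\in L^1\cap W^{1,1}_{\rm loc}$, and put $m=\int u$. Then, with $c>0$ depending only on $N$,
\[
\int\varphi^*(\nabla\psi)\,u-Nm-\int u\log\frac um\ge c\,m\,d\big(u/m,e^{-\varphi}\big)^2 .
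\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:qual}]
Fix a small $\gamma>0$. Constants with the subscript $\gamma$ may depend on it. We prove that $d(f,\ell)+d(g,\ell)\le C\sqrt\gamma$ when $\lambda$ and $\beta$ are both below a threshold depending on $N$ and $\gamma$. This suffices, because Theorem~\ref{thm:BFR} covers all $\lambda$ above that threshold. After a dilation, we may assume that $\max g=1$. We put $\lambda'=\lambda/(1-\lambda)$ and $\hat h(x)=h((1-\lambda)x)$, so that
\begin{equation}\label{hat}
\hat h(x)\ge g(y)^\lambda f(x-\lambda'y)^{1-\lambda}\quad\forall\,x,y,\qquad\int\hat h\le1+C\lambda .
\end{equation}

\step{1}{entropy bounds}
Let $y(x)$ be the Brenier map from $f$ to $g$, and let $L=\log f-\log g(y)$. By \cite{McC}, $Dy$ is $f$-almost everywhere symmetric and positive definite, with determinant $e^L$. Changing variables and using the concavity of $\det^{1/N}$, we find
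\[
\int h\ge\int fe^{-\lambda L}\det\big((1-\lambda)I+\lambda Dy\big)\ge\int f\,\xi(L/N)^N,\qquad\xi(s)=(1-\lambda)e^{-\lambda s}+\lambda e^{(1-\lambda)s}.
\]
The function $\xi$ is convex, with $\xi(0)=1$, $\xi'(0)=0$ and $\xi''\ge\lambda/6$ on $[-1,1]$. So $\xi(s)\ge1+\frac\lambda{12}\min\{s^2,|s|\}$. Since $\log f\le L$, we obtain
\begin{equation}\label{upper}
\int f\log_+f\le\int f|L|\le C\sqrt\beta .
\end{equation}
By \eqref{hat}, $\int f^{1-\lambda}\le1+C\lambda$. Together with \eqref{upper} and $f^{1-\lambda}\ge f-\lambda f\log f$, this gives
\begin{equation}\label{ent}
\|f^{1-\lambda}-f\|_1\le C\lambda,\qquad\int f|\log f|\le C,\qquad\int g|\log g|=\int f|\log f-L|\le C .
\end{equation}
So there is $t=t(N,\gamma)>0$ such that $A=\{f\ge t\}$ and $B=\{g\ge t\}$ satisfy $\int_Af\ge1-\gamma$ and $\int_Bg\ge1-\gamma$.

\step{2}{an affine normalization}
Let $\omega(v)=\|f-f(\cdot+v)\|_1$. This function is even and subadditive. If $\omega(v)\le\frac14$, then $\int_Af(\cdot+v)\ge\frac14$. Integrating in $v$, we get
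\begin{equation}\label{sub}
|\{\omega\le\tfrac14\}|\le4|A|\le4/t .
\end{equation}
For $y\in B$, \eqref{hat} and \eqref{ent} give $\|\hat h-f(\cdot-\lambda'y)\|_1\le C_\gamma\lambda$. Hence $\omega(\lambda'v)\le C_\gamma\lambda$ for all $v$ in the compact set $D=B-B$, which has measure at least $\frac12$.

Choose $v_1,\dots,v_N\in D$ maximizing $V=|\det(v_1,\dots,v_N)|$. By Cramer's rule, $D\subset\sum_i[-1,1]v_i$, so $V\ge2^{-N-1}$. Let $\Lambda$ be the lattice generated by the $v_i$, and let $P=\sum_i[0,1)v_i$. Denote by $P_j$ the set of points of $P$ congruent modulo $\Lambda$ to a sum of $j$ elements of $D$. Then $|P_1|\ge2^{-N-1}$. By Kneser's inequality \cite{Kne}, the sum of two nonempty compact subsets of a torus is either the whole torus or has measure at least the sum of their measures. Thus $|P_j|\ge\min\{V,2^{-N-1}j\}$. Subadditivity gives
\begin{equation}\label{lattice}
\omega\Big(\lambda'\big(p+\textstyle\sum k_iv_i\big)\Big)\le C_\gamma\lambda\,(j+\max|k_i|)\qquad\text{for }p\in P_j,\ k\in\mathbb Z^N .
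\end{equation}
Take $j=\lfloor c_\gamma/\lambda\rfloor$ and $0\le k_i<j$, with $c_\gamma$ so small that the right side is at most $\frac14$. Then \eqref{sub} yields $(\lambda'j)^N\min\{V,2^{-N-1}j\}\le4/t$. For small $\lambda$, this forces $V\le C_\gamma$.

Now use \eqref{lattice} with $j=\lceil2^{N+1}V\rceil\le C_\gamma$, for which $P_j=P$. We apply the volume-preserving map $v_i\mapsto V^{1/N}e_i$, and translate $g$ and $h$. After this,
\begin{equation}\label{norm}
\omega(v)\le C_\gamma(\lambda+|v|)\quad\forall\,v\in\R^N,\qquad|y|\le C_\gamma\quad\forall\,y\in B .
\end{equation}

\step{3}{localization to a cube}
Tile $\R^N$ by cubes of side $R$, and shrink each one by $C_\gamma\lambda$. This gives closed cubes $Q_i$ such that the sets $Q_i+\lambda'B$ are disjoint. Let $m_i=\int_{Q_i}f$. If $R=R(N,\gamma)$ is large, averaging shows that $\sum m_i\ge1-\gamma\lambda$ for some position of the tiling.

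Let $f_i=f\chi_{Q_i}$, and let $h_i$ be the smallest function such that $f_i,g\chi_B,h_i$ satisfy \eqref{cond}. The $h_i$ are upper semicontinuous with disjoint supports, so $\sum h_i\le h$. Moreover,
\[
\int h_i\ge m_i^{1-\lambda}(1-\gamma)^\lambda\ge m_i+\lambda m_i\big(\log(1/m_i)-2\gamma\big).
\]
Summing, with $\beta\le\gamma$, we find $\sum m_i\log(1/m_i)\le4\gamma$. If $m=m_1$ is the largest mass, it follows that
\begin{equation}\label{cube}
m\ge1-5\gamma,\qquad\int h_1\le m+4\gamma\lambda .
\end{equation}
We translate $f$ and $h$ so that $Q_1$ is centered at the origin.

\step{4}{smoothing}
For $r\in(0,1)$, let $\rho$ be the probability density proportional to $\exp(-\sqrt{1+|x/r|^2})$, and let $u=f_1*\rho=e^{-\psi}$. Then $|\nabla\psi|\le1/r$ and $|D^2\psi|\le C/r^2$. By \eqref{upper}, $\int_{\{f>2\}}f\le C\sqrt\beta$. With \eqref{norm}, this gives
\[
\|f_1-f_1(\cdot+v)\|_1\le\omega(v)+2|Q_1\Delta(Q_1-v)|+C\sqrt\beta\le C_\gamma(\lambda+|v|+\sqrt\beta),
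\]
and hence $\|u-f_1\|_1\le C_\gamma(\lambda+r+\sqrt\beta)$.

We next compare entropies. Put $\bar f=\min\{f_1,2\}$, so that $\int f_1\log f_1\le\int\bar f\log\bar f+C\sqrt\beta$. On $2Q_1$ we use the pointwise inequality $\bar f\log\bar f\le u\log u+C|u-\bar f|^{1/2}$. Outside $2Q_1$ we have $u(x)\le\max_{x'\in Q_1}\rho(x-x')$, so the integral of $u|\log u|$ there tends to zero with $r$, uniformly in $f$. We can therefore fix $r=r(N,\gamma)$ such that, for small $\lambda$ and $\beta$,
\begin{equation}\label{smooth}
\|u-f_1\|_1\le\gamma,\qquad\int f_1\log f_1\le\int u\log u+\gamma .
\end{equation}

Let $k=f_1\log f_1$ and $\hat h_1(x)=h_1((1-\lambda)x)$. For $y\in B$, the inequality $e^s\ge1+s$ gives
\[
\hat h_1(x)\ge\big(1+\lambda\log g(y)\big)f_1(x-\lambda'y)-\lambda k(x-\lambda'y).
\]
Convolving with $\rho$ and expanding in $\lambda$, we get
\[
\hat h_1*\rho\ge u+\lambda u\,\big(y\cdot\nabla\psi+\log g(y)\big)-\lambda\,k*\rho-C_\gamma\lambda^2\,(u+|k|*\rho).
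\]
We maximize over $y\in B$ at each point and integrate. Write $\Psi(p)=\max_{y\in B}(p\cdot y+\log g(y))$. Since $\int\hat h_1=(1-\lambda)^{-N}\int h_1$, \eqref{ent}, \eqref{cube} and \eqref{smooth} yield
\[
\int\Psi(\nabla\psi)\,u-Nm-\int u\log u\le5\gamma+C_\gamma\lambda\le6\gamma .
\]

Let $\varphi(y)=\max_{|p|\le1/r}(p\cdot y-\Psi(p))$ and $\ell=e^{-\varphi}$. Then $\ell$ is log-concave and integrable, $\ell\ge g\chi_B$, and $\varphi^*(p)=\Psi(p)$ for $|p|\le1/r$. With $I=\int\ell\ge1-\gamma$, Theorem~\ref{thm:LSI} applied to $\ell/I$ gives
\[
m\log(I/m)+c\,m\,d(u/m,\ell/I)^2\le6\gamma .
\]
Thus $I\le1+C\gamma$, which implies $\|g-\ell\|_1\le C\gamma$. By \eqref{cube} and \eqref{smooth}, we also get $d(f,\ell)\le C\sqrt\gamma$.
\end{proof}

From now on $N=n+1$. We say that two sets are \emph{$\delta$-close} if their symmetric difference has $\mu$-measure at most $\delta$.

\begin{corollary}\label{cor:sets}
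For every $\sigma>0$ there is $\beta\in(0,1)$, independent of $\lambda$, with the following property. Let $B_0,B_1,B\subset\R^N$ be compact sets with
\[
B\supset B_0\oplus B_1,\qquad\mu(B_0)=\mu(B_1)=a>0,\qquad\mu(B)\le(1+\beta\lambda)a .
\]
Then there are a convex set $L$ and a vector $w$ with $|T(w)|\le\sigma$ such that each of $B$, $B_0+\lambda w$ and $B_1-(1-\lambda)w$ is $\sigma a$-close to $L$.
\end{corollary}

\begin{proof}
It is enough to prove this for small $\sigma$, with $C\sigma$ in place of $\sigma$. Apply Proposition~\ref{prop:qual} to the three indicators multiplied by $e^T/a$, and take $\beta\le\sigma$. We obtain a log-concave function $\ell$ and a vector $w$ such that
\[
\int|\chi_{B_0}-\ell|\,d\mu\le\sigma a,\qquad\int\big|\chi_{B_0}-e^{T(w)}\chi_{B_1-w}\big|\,d\mu\le\sigma a .
\]
By the first bound, $B_0$ is $2\sigma a$-close to the convex set $\{\ell\ge\frac12\}$. Restricting the second integral to $B_0$ gives $|1-e^{T(w)}|\le\sigma$, and so $B_0$ is $2\sigma a$-close to $B_1-w$. Finally, $B-\lambda w$ contains $B_0\cap(B_1-w)$ and has measure at most $(1+C\sigma)a$. We take $L=\{\ell\ge\frac12\}+\lambda w$.
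\end{proof}

\section{Convex bodies with almost full caps}\label{sec:caps}

All half-spaces are closed. We use two standard properties of log-concave probability densities $\phi$; see \cite{BGVV} for background.
\begin{enumerate}
\item[(a)] On $\R$, let $\Phi$ be the distribution function. Then $1-\Phi$ is log-concave. Also $\phi\circ\Phi^{-1}$ is concave, and so $\phi\ge\|\phi\|_\infty\min\{\Phi,1-\Phi\}$.
\item[(b)] On $\R^N$, for every $\eta>0$ there is $\gamma=\gamma(N,\eta)>0$ such that, for all $Z$ outside a set of mass less than $\eta$, every half-space containing $Z$ has mass at least $\gamma$.
\end{enumerate}
To see (b), put $\phi$ in isotropic position. Then $\phi\le C$. For some $t=t(N,\eta)>0$, the convex set $\{\phi\ge t\}$ has mass at least $1-\eta/2$ and contains a centered ball of radius $c$. For small $s=s(N,\eta)$, the set $(1-s)\{\phi\ge t\}$ has mass greater than $1-\eta$. Each of its points is the center of a ball of radius $cs$ on which $\phi\ge t$.

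The next lemma upgrades almost convexity of all caps to almost fullness.

\begin{lemma}\label{lem:dense}
For every $\eta\in(0,1)$ there is $\sigma=\sigma(N,\eta)>0$ such that the following holds. Let $S$ be a compact subset of a convex body $K\subset\R^N$. Assume that, for each half-space $\Pi$, the set $S\cap\Pi$ is $\sigma\mu(S\cap\Pi)$-close to a convex set, and that
\[
\theta:=\inf\Big\{\frac{\mu(S\cap\Pi)}{\mu(K\cap\Pi)}:\ \Pi\text{ a half-space},\ \mu(K\cap\Pi)>0\Big\}>0 .
\]
Then $\theta\ge1-\eta$.
\end{lemma}

\begin{proof}
Suppose not. Choose a cap $Q=K\cap\Pi'$ such that $m=\mu(S\cap\Pi')<\min\{2\theta,1-\eta\}\,\mu(Q)$. If $\mu(S)\le2m$, let $\Pi$ be a half-space containing $K$. Otherwise let $\Pi\supset\Pi'$ be a parallel half-space with $\mu(S\cap\Pi)=2m$. Let $L\subset K\cap\Pi$ be a compact convex set that is $2\sigma m$-close to $S\cap\Pi$.

For small $\sigma$ we have $\mu(L\cap Q)\le(1-\eta/2)\mu(Q)$. By (b), there are $\gamma=\gamma(N,\eta)>0$ and $Z\in Q\setminus L$ such that every half-space $\Pi''\ni Z$ satisfies $\mu(Q\cap\Pi'')\ge2\gamma\mu(Q)$. Hence
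\begin{equation}\label{depth}
\mu(S\cap\Pi'')\ge2\theta\gamma\mu(Q)\ge\gamma m\qquad\text{whenever }Z\in\Pi''.
\end{equation}
Choose an affine function $v$ with $v(Z)=0$ and $v<0$ on $L$. Then
\begin{equation}\label{empty}
\mu(S\cap\Pi\cap\{v\ge0\})\le2\sigma m .
\end{equation}
If $\Pi\supset K$, this contradicts \eqref{depth} for $\sigma<\gamma/2$.

In the remaining case, write $\Pi=\{u\ge0\}$ and $\Pi'=\{u\ge1\}$ with $u$ affine. Perturbing $v$, we may assume that $\nabla u$ and $\nabla v$ are linearly independent. For $t\in[0,1]$, consider the half-spaces
\[
\Pi^t=\{(1-t)(u-u(Z))+tv\ge0\},
\]
which all contain $Z$. Let $a_-(t)$, $a_0(t)$ and $a_+(t)$ be the measures of the parts of $S\cap\Pi^t$ on which $u<0$, $0\le u<1$ and $u\ge1$, respectively. Since $u(Z)\ge1$, we have $v\ge0$ on $\Pi^t\cap\{u<1\}$. So \eqref{empty} gives $a_0(t)\le2\sigma m$. It also gives $a_+(1)\le2\sigma m$, while $a_-(0)=0$. By \eqref{depth} and continuity, for small $\sigma$ there is $t$ with
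\[
a_-(t)=a_+(t)\ge\gamma m/3 .
\]

Under the normalized measure $\mu|_L$, the function $u$ has a log-concave law on $[0,\infty)$ that gives mass at most $\frac23$ to $[1,\infty)$. By (a), for a suitable $R=R(\gamma)>1$ and small $\sigma$,
\[
\mu(S\cap\{u\ge R\})\le3m(2/3)^R+2\sigma m\le\gamma m/6 .
\]
Now take the convex set approximating $S\cap\Pi^t$. The law of $u$ on it is log-concave. For small $\sigma$, this law gives mass at least $\frac15$ to each of $(-\infty,0)$ and $[1,R]$, and mass at most $C\sigma/\gamma$ to $[0,1]$. But by (a), its density on $[0,1]$ is at least $1/(25R)$. This is a contradiction when $\sigma$ is small.
\end{proof}

We now select the bodies. Choosing an extremal subset so that all further restrictions are controlled is in the spirit of Petridis \cite{Pet}, and an extremal truncation is also used for $f=g$ in \cite{FHT25}.

Let $S_0,S_1$ be compact sets of equal measure. We call half-spaces $\Pi_0=\{b\cdot X\ge s_0\}$, $\Pi_1=\{b\cdot X\ge s_1\}$ and $\Pi=\Pi_0\oplus\Pi_1$ \emph{balanced} if $\mu(S_0\cap\Pi_0)=\mu(S_1\cap\Pi_1)$. By the intermediate value theorem, any one of the three may be prescribed.

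\begin{prop}\label{prop:select}
For every $\eta>0$ there is $\beta\in(0,1)$, independent of $\lambda$, with the following property. Let $0<\eps\le\beta\lambda/10$, and let $A_0,A_1\subset\R^N$ be compact sets such that $\mu(A_0)=\mu(A_1)\ge1-\eps$ and $\mu(A)\le1+\eps$, where $A=A_0\oplus A_1$. Then there are convex bodies $K_0$, $K_1$ and $K=K_0\oplus K_1$ such that the sets $S_0=A_0\cap K_0$, $S_1=A_1\cap K_1$ and $S=A\cap K$ satisfy:
\begin{enumerate}
\item[(i)] $\mu(S_0)=\mu(S_1)=:m\ge1-4\eps/(\beta\lambda)\ge\frac12$, and $\mu(S)\le m+3\eps$;
\item[(ii)] $\mu(K_0\setminus S_0)\le m/4$ and $\mu(K_1\setminus S_1)\le m/4$;
\item[(iii)] for all balanced $\Pi_0,\Pi_1,\Pi$ there is $w$ with $|T(w)|\le\eta$ such that each of
\[
(S_0\cap\Pi_0)+\lambda w,\quad(K_0\cap\Pi_0)+\lambda w,\quad(S_1\cap\Pi_1)-(1-\lambda)w,\quad(K_1\cap\Pi_1)-(1-\lambda)w
\]
is $\eta\,\mu(K\cap\Pi)$-close to $K\cap\Pi$.
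\end{enumerate}
\end{prop}

\begin{proof}
Choose $\kappa>0$ with $\kappa\,(\mu(\co A_0)+\mu(\co A_1)+\mu(\co A))\le\eps$. Consider compact convex sets $K_i\subset\co A_i$, possibly empty, with $\mu(S_0)=\mu(S_1)=m$. Among them, minimize
\[
J=\mu(S)-(1+\beta\lambda)m+\kappa\big(\mu(K_0)+\mu(K_1)+\mu(K)\big).
\]
Hausdorff convergence of convex sets implies almost everywhere convergence of their indicators, so a minimizer exists by Blaschke's selection theorem. Comparing it with the pair $(\co A_0,\co A_1)$ gives
\[
(\mu(S)-m)+\beta\lambda\,(\mu(A_0)-m)\le3\eps .
\]
Both terms are nonnegative, by \eqref{muPL} and the inclusion $S\supset S_0\oplus S_1$. This proves (i).

Let $\Pi_0,\Pi_1,\Pi$ be balanced, and put $a=\mu(S_0\cap\Pi_0)$. The sets $K_i\setminus\inte\Pi_i$ form a competitor, and their combination lies in $K\setminus\inte\Pi$. Minimality therefore yields
\begin{equation}\label{caps}
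\mu(S\cap\Pi)+\kappa\big(\mu(K_0\cap\Pi_0)+\mu(K_1\cap\Pi_1)+\mu(K\cap\Pi)\big)\le(1+\beta\lambda)a .
\end{equation}
If $a=0$, all these sets are null. If $a>0$, then $\mu(S\cap\Pi)\ge a$ by \eqref{muPL}, and Corollary~\ref{cor:sets} applies to $S_0\cap\Pi_0$, $S_1\cap\Pi_1$ and $S\cap\Pi$. Furthermore, by \eqref{caps}, each of these three sets fills at least a fraction $\kappa/2$ of the corresponding cap.

Thus, if $\beta$ is small enough, the pairs $(S_0,K_0)$, $(S_1,K_1)$ and $(S,K)$ satisfy the hypotheses of Lemma~\ref{lem:dense} for any prescribed $\eta'>0$. Note that $\beta$ does not depend on $\kappa$. So all caps are filled up to a fraction $\eta'$. For $\eta'$ small, this gives (ii), and together with Corollary~\ref{cor:sets} it gives (iii).
\end{proof}

\section{The general case}\label{sec:general}

We keep the notation of Proposition~\ref{prop:select}. Our aim is the following estimate on the holes.

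\begin{prop}\label{prop:holes}
If $\eta$ is a sufficiently small dimensional constant, then
\[
\mu(K\setminus S)\le(1-2\lambda)\,\mu(K_0\setminus S_0).
\]
\end{prop}

The proof uses Macbeath regions, truncated to suit the weight $e^T$. For Lebesgue measure, their slow variation and their comparison with caps are classical \cite{ELR,BL}.

\begin{proof}
For $Z\in\inte K$, let
\[
M_Z=\{V:\ Z\pm V\in K,\ |T(V)|\le1\},
\]
and let $\|\cdot\|_Z$ be the norm with this unit ball. For $X\in\inte K_0$, define $M_X^0$ in the same way with $K_0$.

\step{1}{geometry of the regions}
We have
\begin{equation}\label{slow}
\tfrac12M_Z\subset M_{Z'}\subset\tfrac32M_Z\qquad\text{for }Z'\in Z+\tfrac12M_Z ,
\end{equation}
and likewise for $M^0$. The first inclusion is immediate. For the second, write $Z'=Z+U$, and note that $Z\pm\frac23V=\frac23(Z'\pm V)+\frac13(Z-2U)$.

Next, we claim that there is a half-space $\Pi'$ with
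\begin{equation}\label{cap}
\Pi'\supset Z+10M_Z,\qquad\mu(K\cap\Pi')\le Ce^{T(Z)}|M_Z| .
\end{equation}
Let $D=\{V:Z+V\in K,\ T(V)\ge-1\}$, so that $M_Z=D\cap(-D)$. The gauge $p$ of $D$ is the support function of its polar body. Let $b$ be the barycenter of that polar body. Then $|b\cdot V|\le\|V\|_Z$. The distance from the barycenter of a convex body to a supporting hyperplane is at least $\frac1{N+1}$ of the corresponding width. Therefore
\[
p(V)-b\cdot V\ge\frac{p(V)+p(-V)}{N+1}\ge\frac{\|V\|_Z}{N+1}.
\]
Set $\Pi'=Z+\{b\cdot V\ge-10\}$. If $b=0$, take instead any half-space containing $Z+10M_Z$. For $Z+V\in K\cap\Pi'$ we have $p(V)\le\max\{1,-T(V)\}$. So either $\|V\|_Z\le11(N+1)$, or $T(V)\le10-\|V\|_Z/(N+1)$. In both cases $e^{T(V)}\le Ce^{-\|V\|_Z/(N+1)}$, and integration gives \eqref{cap}.

\step{2}{the three bodies look alike near matching points}
We show that each $Z\in\inte K$ can be written as $Z=(1-\lambda)X_Z+\lambda Y_Z$, with $|T(Y_Z-X_Z)|\le\eta$, in such a way that
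\begin{equation}\label{local}
\big|\big(B\,\Delta\,(K-Z)\big)\cap10M_Z\big|\le C\eta|M_Z|\qquad\text{for }B=S_0-X_Z,\ K_0-X_Z,\ S_1-Y_Z,\ K_1-Y_Z .
\end{equation}
If $\mu(K)\le2\mu(K\cap\Pi')$, take balanced half-spaces containing $K_0$, $K_1$ and $K$. Otherwise take balanced half-spaces with $\Pi\supset\Pi'$ and $\mu(K\cap\Pi)=2\mu(K\cap\Pi')$. Let $w$ be given by Proposition~\ref{prop:select}(iii), and set $X_Z=Z-\lambda w$ and $Y_Z=Z+(1-\lambda)w$.

In the second case, (iii) forces $\Pi_0+\lambda w$ and $\Pi_1-(1-\lambda)w$ to meet $\Pi\setminus\Pi'$. Being parallel to $\Pi'$, they then contain $\Pi'$. So in both cases the half-spaces may be dropped from (iii) inside $Z+10M_Z$. There the density of $\mu$ is at least $e^{T(Z)-10}$, and \eqref{local} follows from \eqref{cap}.

A closed convex set that covers more than half of a centrally symmetric body contains its center. Apply this to $V+\frac12M_Z$ with $V\in\frac12M_Z$. For small $\eta$, \eqref{local} gives
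\begin{equation}\label{half}
X_Z+\tfrac12M_Z\subset K_0,\qquad Y_Z+\tfrac12M_Z\subset K_1 .
\end{equation}
Since $K=K_0\oplus K_1$, we also have $(1-\lambda)M^0_{X_Z}\subset M_Z$. Hence $\frac12M_Z\subset M^0_{X_Z}\subset2M_Z$, and by \eqref{slow},
\begin{equation}\label{comp}
\tfrac14M_Z\subset M_X^0\subset3M_Z\qquad\text{for }X\in X_Z+\tfrac14M_Z .
\end{equation}

\step{3}{the matching is consistent}
We claim that
\begin{equation}\label{cons}
X\in(X_Z+\tfrac14M_Z)\cap(X_{Z'}+\tfrac14M_{Z'})\quad\Longrightarrow\quad Y_{Z'}-Y_Z\in6M_X^0 .
\end{equation}
Otherwise there is $t\in(0,\frac12)$ such that $U=t(Y_{Z'}-Y_Z)$ lies on the boundary of $3M_X^0$. Note that $|T(U)|\le\frac12+2\eta\le1$. By \eqref{half} and convexity, $U+\frac14M_Z\subset K_1-Y_Z$. By \eqref{comp}, this set also lies in $10M_Z$. So \eqref{local} shows that $K_0-X_Z$ covers more than half of it, and thus $X_Z+U\in K_0$. Since $X-X_Z\in M_X^0$, we have $2X-X_Z\in K_0$ as well. The midpoint of these two points is $X+U/2$, which therefore lies in $K_0$. Exchanging $Z$ and $Z'$ gives $X-U/2\in K_0$. Hence $U\in2M_X^0$, a contradiction.

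\step{4}{large weights}
Let $\lambda\ge\frac1{100}$ and $Z\in\inte K$. By \eqref{local}, the set of $V\in M_Z$ with $X_Z+\lambda V\notin S_0$ or $Y_Z-(1-\lambda)V\notin S_1$ has measure at most $C\eta|M_Z|$. For small $\eta$ there is a $V\in M_Z$ outside this set, and then $Z\in S_0\oplus S_1\subset S$. So $\mu(K\setminus S)=0$. From now on $\lambda<\frac1{100}$.

\step{5}{a partition of unity}
Choose a maximal family of points $Z_j\in\inte K$ such that the sets $Z_j+\frac1{100}M_{Z_j}$ are disjoint. We abbreviate the subscript $Z_j$ to $j$. By maximality and \eqref{slow}, the sets $Z_j+\frac1{25}M_j$ cover $\inte K$. Put
\[
\vartheta_j(Z)=(1-10\|Z-Z_j\|_j)_+,\qquad\omega_j=\vartheta_j\Big/\sum_k\vartheta_k\quad\text{on }\inte K,
\]
and $\omega_j=0$ elsewhere. The denominator is at least $\frac12$.

If the support of $\vartheta_j$ meets $Z+\frac12M_Z$, then $\frac13M_Z\subset M_j\subset3M_Z$ by \eqref{slow}. Comparing volumes, we see that there are at most $C$ such indices. Consequently, on $Z+\frac12M_Z$ at most $C$ of the $\omega_j$ are nonzero, and each is $C$-Lipschitz for $\|\cdot\|_Z$.

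Let $B_j=S_1\cap(Y_j+\frac1{100}M_j)$. By \eqref{local}, $|B_j|\ge c|M_j|$. Define
\[
\omega_j^+(X)=\max_{Y\in B_j}\omega_j((1-\lambda)X+\lambda Y).
\]
This function vanishes outside $X_j+\frac14M_j$. We claim that
\begin{equation}\label{overlap}
\sum_j\omega_j^+(X)\le1+C\lambda\qquad\forall\,X\in\R^N .
\end{equation}
Fix $k$ with $\omega_k^+(X)>0$, and let $Z=(1-\lambda)X+\lambda Y_k$, so that $Z\in Z_k+\frac14M_k$. If $\omega_j^+(X)>0$ and $Y\in B_j$, then \eqref{cons}, \eqref{comp} and \eqref{slow} give
\[
Y-Y_k\in7M_X^0\subset21M_k\subset42M_Z .
\]
So all the points $(1-\lambda)X+\lambda Y$ that matter lie in $Z+42\lambda M_Z\subset Z+\frac12M_Z$. Since $\sum_j\omega_j(Z)=1$, the Lipschitz bound proves \eqref{overlap}.

\step{6}{small holes shrink quickly}
Let $E=\inte K\setminus S$ and $E_0=K_0\setminus S_0$. Fix $j$ and $s>0$, and consider the open sets
\[
\Omega=\{Z\in E:\ \omega_j(Z)e^{T(Z)}>s\},\qquad\Omega'=\frac{\Omega-\lambda B_j}{1-\lambda}.
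\]
We have $\Omega'\subset X_j+\frac14M_j\subset K_0$. The set $\Omega'$ is disjoint from $S_0$, because $S_0\oplus S_1\subset S$. So $|\Omega|\le|\Omega'|\le C\eta|M_j|$ by \eqref{local}. If $\Omega\neq\emptyset$, the Brunn--Minkowski inequality gives
\[
|\Omega'|\ge\big(|\Omega|^{1/N}+\lambda|B_j|^{1/N}\big)^N\ge(1+c\lambda\eta^{-1/N})\,|\Omega| .
\]
Moreover, $|T(X-Y)|\le1$ for $X\in\Omega'$ and $Y\in B_j$. Hence $\Omega'\subset\{X\in E_0:e^\lambda\omega_j^+(X)e^{T(X)}>s\}$. Integrating in $s$, we obtain
\[
(1+c\lambda\eta^{-1/N})\int_E\omega_j\,d\mu\le e^\lambda\int_{E_0}\omega_j^+\,d\mu .
\]
We sum over $j$ and use \eqref{overlap}, which gives $(1+c\lambda\eta^{-1/N})\mu(E)\le(1+C\lambda)\mu(E_0)$. Since $C$ and $c$ do not depend on $\eta$, the proposition follows for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Fix $\eta$ as in Proposition~\ref{prop:holes}, take $\beta$ from Proposition~\ref{prop:select}, and let $c_n=\beta/10$. The set $\mathcal S_f=\{(x,T):e^T\le f(x)\}$ has $\mu(\mathcal S_f)=\int f$, and \eqref{cond} gives $\mathcal S_f\oplus\mathcal S_g\subset\mathcal S_h$. Choose compact sets $A_0\subset\mathcal S_f$ and $A_1\subset\mathcal S_g$ of equal measure at least $1-\eps$, and apply Proposition~\ref{prop:select}.

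Let $e_i=\mu(K_i\setminus S_i)\le m/4$ and $\Gamma=\mu(K_0)^{1-\lambda}\mu(K_1)^\lambda\ge\frac12$. From the inequality $s^\lambda\ge1+\lambda(1-1/s)$ we get
\[
\Gamma\ge m+e_0+\lambda\,\frac{m+e_0}{m+e_1}\,(e_1-e_0)\ge m+\big(1-\tfrac54\lambda\big)e_0+\tfrac45\lambda e_1 .
\]
On the other hand, Proposition~\ref{prop:holes} gives $\mu(K)\le m+3\eps+(1-2\lambda)e_0$. Together with \eqref{muPL}, these yield
\[
0\le\mu(K)-\Gamma\le3\eps-\tfrac34\lambda(e_0+e_1).
\]
Therefore $e_0+e_1\le4\eps/\lambda$ and $\mu(K)\le(1+6\eps)\Gamma$.

Set $F(x)=\int\chi_{K_0}(x,T)e^T\,dT$, and define $G$ and $H$ in the same way from $K_1$ and $K$. By the Pr\'ekopa--Leindler inequality on the vertical lines, these functions are log-concave and satisfy \eqref{cond}. Their integrals are $\mu(K_0)$, $\mu(K_1)$ and $\mu(K)$. Finally, $S_0\subset\mathcal S_f\cap K_0$, so
\[
\|f-F\|_1\le\mu(\mathcal S_f\Delta K_0)\le1-m+e_0\le C_n\eps/\lambda .
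\]
In the same way, $\|g-G\|_1\le1-m+e_1$ and $\|h-H\|_1\le1+\eps-m+e_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By homogeneity we may assume that $\int f=\int g=1$. We first find a log-concave probability density $\ell$ such that
\[
d(f,\ell)+d(g,\ell)<\delta:=C\sqrt{n\eps/\lambda}+C_n\eps/\lambda ,
\]
with $C$ absolute. If $f$ and $g$ are log-concave, Theorem~\ref{thm:lc} gives this with $\ell=f$ and without the last term. In general it is trivial for $\eps>c_n\lambda$, provided $C_n$ is large. For $\eps\le c_n\lambda$, take $F$ and $G$ from Theorem~\ref{thm:linear}, apply Theorem~\ref{thm:lc} to $F/\int F$ and $G/\int G$, and put $\ell=F/\int F$.

After translating $\ell$, there is $w$ with $\|f-\ell\|_1+\|g(\cdot+w)-\ell\|_1<\delta$. Let $\tilde h=\ell(\cdot-\lambda w)$. To control $h$ we argue as in \cite{FHT25}. Condition \eqref{cond} gives $h(x+\lambda w)\ge\min\{f(x),g(x+w)\}$, and so $\int(\tilde h-h)_+<\delta$. Since $\int h<1+\eps$, we get $\|h-\tilde h\|_1<2\delta+\eps$. Hence $\Delta(f,g,h)\le\min\{3,\,3\delta+\eps\}$, which proves both assertions.
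\end{proof}

\end{document}
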